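\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[width=15cm,height=24cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\bq}{\mathbf q}
\newcommand{\sV}{\mathsf V}
\newcommand{\se}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bth}{\beta_{\mathrm{th}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

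\title{Slow modes and complexity of spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the small eigenvalues of the generator of Langevin dynamics for the spherical pure $p$-spin model. For every $p\ge3$ and every temperature, their number grows at the exponential rate given by the TAP complexity. The rate is the same for all cutoffs between $e^{-o(N)}$ and $o(N)$. This proves the prediction of Biroli and Kurchan for the trace of the Langevin semigroup. We also resolve the count by energy, and identify the energy and the correlation function of a typical slow mode. The main tool, which is not specific to spin glasses, bounds the number of slow modes of a diffusion on the sphere through a matrix-valued stochastic localization.
\end{abstract}
\maketitle

\section{Introduction}

How many metastable states does the dynamics of a glass have? Can they all be found by counting the critical points of a free energy? We answer these questions, at the exponential scale, for the Langevin dynamics of the spherical pure $p$-spin model.

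There are two ways to count states. The static one counts solutions of the Thouless--Anderson--Palmer (TAP) equations \cite{KPV93,CS95}. Auffinger, Ben Arous and \v Cern\'y \cite{ABC13} used random matrix theory to compute the mean number of critical points of the Hamiltonian and of the TAP functional. They pointed to the metastability of Langevin dynamics as a possible application. Subag \cite{Sub17a} then proved that the number of low critical points concentrates. The dynamic way, due to Gaveau and Schulman \cite{GS98}, counts the small eigenvalues of the generator. It uses no mean-field ansatz, and it detects every trap, whatever its shape. Biroli and Kurchan \cite{BK01} evaluated the trace of the semigroup by a formal saddle point computation and predicted that the two counts agree. The dynamic count is also the zero-temperature entropy of the quantum model studied in \cite{FBKR19}.

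In a fixed dimension and at vanishing temperature, the small eigenvalues correspond to the local minima \cite{HKN04,BGK05}. Here the temperature is fixed and the dimension diverges. A state is then a band of macroscopic size on which the energy need not be convex, and at low temperature most states are only marginally stable. Gheissari and Jagannath \cite{GJ19} proved that the spectral gap is of order one at high temperature and exponentially small at low temperature; see \cite{Bad26} for recent bounds in mixed models. The closest result to ours is due to Ben Arous and Jagannath \cite{BJ24}. For $p\ge4$, below the temperature of Barrat, Burioni and M\'ezard \cite{BBM96}, they construct exponentially many metastable bands around critical points. These works concern the first eigenvalue or bound the number of traps from below. To our knowledge, no upper bound of the predicted order was known in the glassy phase. Such a bound has to rule out a larger family of traps unrelated to the TAP equations.

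We prove the matching upper and lower bounds for all $p\ge3$ and all temperatures. Section~\ref{s:main} contains the statements. In Section~\ref{s:central} we prove the central inequality, which bounds the number of slow modes in terms of the dynamics in a random external field. It comes from following the von Neumann entropy of a Gram matrix along Eldan's stochastic localization \cite{Eld13,CE22}. The argument borrows from the theory of quantum measurement \cite{Gro71} and from area theorems in information theory \cite{MMU08,Ver10}. Localization was combined with spectral projections, for another purpose, in \cite{KL22}.

In Section~\ref{s:dyn} we show that every locally stationary measure, in the sense of \cite{LMRRW24}, obeys the mode-coupling equation and the TAP equations. The mode-coupling equation goes back to \cite{CHS93}. It was derived rigorously for uniform, Gibbs and band initial conditions in \cite{BDG06,DGM07,DS20,DS25}. We need it for initial conditions that depend on the disorder in an arbitrary way. As in \cite{BG95}, we start from the fact that Girsanov's density is Gaussian in the disorder.

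Section~\ref{s:upper} gives the upper bound. Section~\ref{s:lower} gives the lower bound, using the band computation of \cite{Sub17b,BJ24}. The bands need not be disjoint, and we separate them by means of the dynamics. Appendix~\ref{a:ineq} contains an elementary inequality.

\section{Notation and main results}\label{s:main}

Fix $p\ge3$ and $\beta>0$. Let $S_N\subset\R^N$ be the sphere of radius $\sqrt N$, with uniform probability measure $\omega$. The Hamiltonian is
\[
H_{N,p}(x)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^NJ_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p},
\]
with independent standard Gaussian couplings. We put $U=-\beta H_{N,p}$ and $\xi(q)=\beta^2q^p$, so that $\E\, U(x)U(x')=N\xi(x\cdot x'/N)$. We write $\nabla,\nabla^2,\Delta$ for derivatives on the sphere, $\partial$ for derivatives in $\R^N$, and $\Pi_x$ for the projection onto $x^\perp$. The Gibbs measure and the Langevin generator are
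\[
\pi(\mathrm dx)\propto e^{U(x)}\omega(\mathrm dx),\qquad L=\Delta+\nabla U\cdot\nabla .
\]

Let $\cN_N(\lambda)$ be the number of eigenvalues of $-L$ in $[0,\lambda)$, with multiplicity. Let $\cN_N(\lambda;u)$ be the same number for the Dirichlet problem in $\{H_{N,p}<Nu\}$. It is the largest dimension of a space of smooth functions, compactly supported in this set, on which $\int|\nabla f|^2\dd\pi<\lambda\int f^2\dd\pi$ for $f\ne0$. We call a sequence $\lambda_N>0$ \emph{admissible} if
\[
\lambda_N=o(N)\qquad\text{and}\qquad\lambda_N\ge e^{-o(N)}.
\]

We now recall the static count. For $q\in[0,1)$ set
\begin{gather*}
\xi_q(r)=\xi(q+(1-q)r)-\xi(q)-(1-q)\xi'(q)r,\qquad w(q)=(1-q)^2\xi''(q),\\
a(q)=\frac{1+w(q)}{1-q},\qquad g(q)=\frac1{1-q}+\xi'(1)-\xi'(q).
\end{gather*}
Note that $g'(q)=(1-w(q))/(1-q)^2$. The TAP functional is $U(m)+\frac N2\log(1-q)+\frac N2\xi_q(1)$, where $q=|m|^2/N$. Its critical points solve $\partial U(m)=a(q)m$, and Plefka's stability condition reads $w(q)\le1$. Put
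\[
E_\infty=2\sqrt{(p-1)/p},\qquad E(w)=\tfrac12E_\infty\big(w^{1/2}+w^{-1/2}\big).
\]
For $q>0$ and $E=E(w(q))$, direct substitution gives
\begin{equation}\label{e:id}
a(q)=p\beta Eq^{p/2-1},\qquad \frac{g(q)-1}p=\beta Eq^{p/2}+\xi_q(1).
\end{equation}
Thus the nonzero TAP solutions are the points $\sqrt q\,\sigma$, where $\sigma\in S_N$ is a critical point of $H_{N,p}$ with value $-NE(w(q))$. In the variable $w\in(0,1]$, the complexity $\Theta_{0,p}$ of \cite{ABC13} is
\begin{equation}\label{e:theta}
\theta(w):=\Theta_{0,p}(-E(w))=\frac12\log\frac{p-1}w-\frac{p-2}{2p}+\frac w{2p}-\frac{p-1}{2pw}.
\end{equation}
It is strictly increasing, and $\theta(1)=\frac12\log(p-1)-\frac{p-2}p>0$. We set $\theta(0)=-\infty$ and $\theta_+=\max(\theta,0)$.

The function $w$ increases up to $q_c=(p-2)/p$ and decreases afterwards. Its maximum is $\beta^2/\bth^2$, where
\[
\bth^2=\frac{p^{p-1}}{4(p-1)(p-2)^{p-2}}.
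\]
Let $q_*$ be the smallest $q\ge q_c$ with $w(q)\le1$. The \emph{TAP complexity} is
\begin{equation}
\Sigma(\beta)=\theta_+(w(q_*))=\theta_+\big(\min\{1,\beta^2/\bth^2\}\big).
\end{equation}
This is the positive part of the exponent in \cite[Theorem 6.1(a)]{ABC13} at $u=-E_\infty$. The inverse temperature in that theorem is $\sqrt2\beta$, because of a different normalization.

Our main result is the following.

\begin{theorem}\label{t:main}
For all $p\ge3$, $\beta>0$ and every admissible sequence $\lambda_N$,
\[
\lim_{N\to\infty}\frac1N\log\cN_N(\lambda_N)=\Sigma(\beta)\qquad\text{in probability.}
\]
\end{theorem}

\begin{corollary}\label{c:trace}
If $t_N\to\infty$ and $\log t_N=o(N)$, then $\frac1N\log\Tr e^{t_NL}\to\Sigma(\beta)$ in probability.
\end{corollary}

Since $t_N$ may diverge arbitrarily slowly, this covers the order of limits in \cite{BK01}, where $N\to\infty$ first.

\begin{remark}
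There are three regimes. Define $\beta_{\rm BBM}<\bth$ by $\theta(\beta_{\rm BBM}^2/\bth^2)=0$; this is the inverse temperature of \cite{BBM96,BJ24}. For $\beta\le\beta_{\rm BBM}$ the number of slow modes is subexponential. The rate then increases strictly until $\bth$, and equals $\frac12\log(p-1)-\frac{p-2}p$ for all $\beta\ge\bth$. In particular, it has already saturated at the dynamical transition $\beta_d>\bth$, where $\beta_d^2=(p-1)^{p-1}/(p(p-2)^{p-2})$.
\end{remark}

The dynamics also recovers the complexity as a function of the energy. Put $u(q)=-(g(q)-1)/(p\beta)$. By \eqref{e:id}, this is the internal energy of a TAP state with self-overlap $q$.

\begin{theorem}\label{t:energy}
For every $q\in[q_*,1)$ and every admissible $\lambda_N$,
\[
\lim_{N\to\infty}\frac1N\log\big(1+\cN_N(\lambda_N;u(q))\big)=\theta_+(w(q))\qquad\text{in probability.}
\]
\end{theorem}

Next we describe a typical slow mode. For $y\in\R^N$, let $L^y$ be the Langevin generator for $U_y(x)=U(x)+y\cdot x$. Let $M^y_\tau(x)\in\R^N$ be the mean position at time $\tau$ of this dynamics started at $x$, and put $M_\tau=M^0_\tau$. The \emph{mode-coupling equation} with parameter $\varrho$ is
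\begin{equation}\label{e:mct}
C'(\tau)+1+\int_0^\tau\big[\xi'(C(\tau-s))-\xi'(1)+\varrho\big]C'(s)\dd s=0,\qquad C(0)=1.
\end{equation}
By Gronwall's lemma it has at most one continuously differentiable solution on $[0,\infty)$, which we denote by $C_\varrho$.

\begin{theorem}\label{t:typical}
Suppose $\Sigma(\beta)>0$ and let $\lambda_N$ be admissible. Let $f_1,\dots,f_D$, $D=\cN_N(\lambda_N)$, be the orthonormal eigenfunctions of $-L$ with eigenvalues below $\lambda_N$, and sample $x$ from $D^{-1}\sum_jf_j^2\,\pi$. Then, for each $\tau\ge0$,
\[
\frac{H_{N,p}(x)}N\to u(q_*),\qquad\frac{x\cdot M_\tau(x)}N\to C_{g(q_*)}(\tau)\qquad\text{in probability},
\]
and $C_{g(q_*)}(\infty)=q_*$.
\end{theorem}

For $\beta\ge\bth$ we have $w(q_*)=1$. The flat average over slow modes is therefore carried by the marginal threshold states of \cite{CK93}.

\begin{remark}
All these results are at the exponential scale. They do not give a spectral gap for $\beta<\beta_{\rm BBM}$, nor the exponential lifetimes of individual states.
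\end{remark}

We now state the two main tools. The first is deterministic. Below, $\Ent$ denotes relative entropy, and $(B_h)_{h\ge0}$ is a standard Brownian motion in $\R^N$, independent of $x$.

\begin{theorem}\label{t:central}
Let $N\ge6$, and let $U$ be any smooth function on $S_N$ with $|\nabla U|\le K\sqrt N$ and $\|\nabla^2U\|\le K$. Let $f_1,\dots,f_D$ be smooth, real and orthonormal in $L^2(\pi)$, and suppose that
\[
\cE:=\frac1D\sum_j\int|\nabla f_j|^2\dd\pi\le N.
\]
Let $x$ have law $\nu=D^{-1}\sum_jf_j^2\,\pi$, and put $y_h=hx+B_h$. Then for all $T>0$ and $h_1\ge1$,
\begin{equation}\label{e:central}
\log D+\Ent(\nu|\omega)\le\frac12\int_0^{h_1}\Big(\E|M_T^{y_h}(x)|^2-\frac{Nh}{1+h}\Big)\dd h+\frac{K_1N}{\sqrt{h_1}}+K_2\sqrt{N\cE},
\end{equation}
where $K_1$ depends only on $K$, and $K_2$ only on $K,T,h_1$.
\end{theorem}

A sequence of probability measures $\nu_N=\varphi_N\pi$, with $\varphi_N\ge0$ smooth, is \emph{locally stationary} if $\int|\nabla\log\varphi_N|^2\dd\nu_N=o(N)$. For the measure $\nu$ above, this integral is at most $4\cE$. Set
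\begin{gather*}
\mu(x)=1+pU(x)/N,\qquad Q(\varrho)=\sup\{r\in[0,1):g(r)\le\varrho\},\\
\cQ=\{q\in[0,1):g(r)>g(q)\text{ for all }r\in(q,1)\}.
\end{gather*}
Every $q\in\cQ$ satisfies $w(q)\le1$. Let $\mathcal B(q,\delta)$ be the set of $x\in S_N$ such that $|\mu(x)-g(q)|\le\delta$ and such that some $m$ with $|m|\le\sqrt N$ satisfies
\[
\big||m|^2/N-q\big|\le\delta,\qquad|x\cdot m/N-q|\le\delta,\qquad|\partial U(m)-a(q)m|\le\delta\sqrt N.
\]

\begin{theorem}\label{t:dyn}
For almost every realization of the disorder the following holds. Let $\nu_N$ be any locally stationary sequence, possibly defined only along a subsequence. Realize $x=x_N\sim\nu_N$ on one probability space, and suppose that $\mu(x_N)$ converges almost surely to a random variable $\mu$. Fix $h\ge0$ and let $y=hx+B_h$.
\begin{itemize}
\item[(a)] Almost surely $C=C_{\mu+h}$ exists and is convex and non-increasing. Its limit at infinity is $Q(\mu+h)$. This number belongs to $\cQ$ and solves $g(q)=\mu+h$.
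\item[(b)] For all $\tau\ge0$, we have $x\cdot M^y_\tau(x)/N\to C(\tau)$ and $|M^y_\tau(x)|^2/N\to C(2\tau)$ in probability.
\item[(c)] For every $\delta>0$, the probability that $x\in\mathcal B(Q(\mu),\delta)$ tends to one.
\end{itemize}
\end{theorem}

We will use two standard facts throughout. First, by a net argument, there is a constant $K$ such that almost surely, for large $N$,
\begin{equation}\label{e:bounds}
\sup_{|x|\le\sqrt N}\|\partial^kU(x)\|_{\rm op}\le KN^{1-k/2},\qquad 0\le k\le3.
\end{equation}
In particular $\mu(x)$ is bounded, so by Skorokhod's theorem the convergence assumed in Theorem~\ref{t:dyn} can always be arranged along a subsequence. Second, if $\|\nabla^2U_y\|\le\kappa$ and $Z$ is the diffusion generated by $L^y$, then the Bakry--\'Emery estimates \cite{BGL14} give
\begin{equation}\label{e:BE}
|\nabla e^{sL^y}f|\le e^{\kappa s}\sup|\nabla f|,\qquad\Var_x f(Z_s)\le2se^{2\kappa s}\sup|\nabla f|^2 .
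\end{equation}
We may take $\kappa=\sup\|\nabla^2U\|+|y|/\sqrt N$. From now on, $K$ denotes constants that do not depend on $N$.

\section{Proof of the central inequality}\label{s:central}

Write $F=(f_1,\dots,f_D)^{\mathsf T}/\sqrt D$, so that $\nu=|F|^2\pi$. For $y=y_h$ put
\[
\tilde\pi_y(\mathrm dx)=\frac{e^{y\cdot x}\pi(\mathrm dx)}{\int e^{y\cdot z}\nu(\mathrm dz)},\qquad A_h=\int FF^{\mathsf T}\dd\tilde\pi_y,\qquad m_h=\E[x\,|\,y_h].
\]
The conditional law of $x$ given $y$ is $|F|^2\tilde\pi_y$. The matrix $A_h$ is positive definite with trace one, and $A_0=I/D$. Define
\[
k(x,x')=F(x)^{\mathsf T}A_h^{-1/2}F(x').
\]
Then $\int k(x,x')^2\tilde\pi_y(\mathrm dx')=|F(x)|^2$. We can therefore introduce a second point $x'$ such that, given $y$, the pair $(x,x')$ has the symmetric law $k^2\,\tilde\pi_y\otimes\tilde\pi_y$.

\begin{lemma}\label{l:ibp}
Let $\psi(x;x',y)$ be smooth in $x$. With all derivatives taken in $x$,
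\[
|\E\,L^y\psi|\le2\sqrt\cE\,\big(\E|\nabla\psi|^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Given $y$, integration by parts shows that the mean of $L^y\psi$ is $-2\iint k\,\nabla k\cdot\nabla\psi\dd\tilde\pi_y\dd\tilde\pi_y$. Also $\iint|\nabla k|^2\dd\tilde\pi_y\dd\tilde\pi_y=\int|\nabla F|^2\dd\tilde\pi_y$. Since $\E\,\tilde\pi_y=\pi$, the mean of the last integral is $\cE$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}\label{l:vn}
We have $\log D\le\frac12\int_0^\infty\E\big[x\cdot x'-|m_h|^2\big]\dd h$, and the integrand is non-negative.
\end{lemma}

\begin{proof}
The matrix $A_h$ is the conditional expectation of $FF^{\mathsf T}(x)/|F(x)|^2$ given the observations up to time $h$. As $h\to\infty$ it converges to this rank-one projection. Hence the mean of $S(A_h)=-\Tr A_h\log A_h$ goes from $\log D$ to $0$.

By the filtering equation, $\mathrm dA_h=\sum_iY^i\dd W^i_h$, where $W$ is the innovation Brownian motion and
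\[
Y^i=X^i-m_h^iA_h,\qquad X^i=\int x_iFF^{\mathsf T}\dd\tilde\pi_y .
\]
In an eigenbasis of $A_h$, with eigenvalues $\alpha_j$, It\^o's formula gives
\[
-\frac{\mathrm d}{\mathrm dh}\E S(A_h)=\frac12\E\sum_{i,j,l}(Y^i_{jl})^2\,\frac{\log\alpha_j-\log\alpha_l}{\alpha_j-\alpha_l}\le\frac12\E\sum_i\Tr\big(A_h^{-1/2}Y^iA_h^{-1/2}Y^i\big).
\]
The inequality holds because the logarithmic mean dominates the geometric mean. The stochastic integral is a true martingale, since $\pm Y^i\le2\sqrt NA_h$. Finally $\Tr X^i=m_h^i$ and $\sum_i\Tr(A_h^{-1/2}X^iA_h^{-1/2}X^i)=\E[x\cdot x'\,|\,y]$. The last sum in the display is thus $\E[x\cdot x'\,|\,y]-|m_h|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:central}]
Let $m_h^0$ be the posterior mean computed from $y_h$ with the prior $\omega$ in place of $\nu$. The whole observation process determines $x$, so Girsanov's theorem gives (see \cite{Ver10})
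\[
\Ent(\nu|\omega)=\frac12\int_0^\infty\E|m_h-m_h^0|^2\dd h=\frac12\int_0^\infty\big(e(h)-N+\E|m_h|^2\big)\dd h,
\]
where $e(h)=\E|x-m^0_h|^2$. By rotation invariance, $e(h)$ does not depend on $\nu$. It is therefore the minimal mean square error under the prior $\omega$, and is at most the error of any rotation-equivariant estimator. Adding Lemma~\ref{l:vn},
\begin{equation}\label{e:sum}
\log D+\Ent(\nu|\omega)\le\frac12\int_0^\infty\big(e(h)-N+\E\,x\cdot x'\big)\dd h .
\end{equation}

Let $h\le h_1$. The estimator $y/(1+h)$ gives $e(h)\le N/(1+h)$. Apply Lemma~\ref{l:ibp} to $\psi=x'\cdot\int_0^TM_s^y(x)\dd s$, for which $L^y\psi=x'\cdot(M_T^y(x)-x)$. By \eqref{e:BE}, $\E|\nabla\psi|^2$ is at most $N$ times a constant depending on $K,T,h_1$. Apply the lemma again, with the two points exchanged, to $M_T^y(x)\cdot\int_0^TM^y_s(x')\dd s$. Together these give
\[
\E\,x\cdot x'\le\E\,M_T^y(x)\cdot M_T^y(x')+K'\sqrt{N\cE}\le\E|M^y_T(x)|^2+K'\sqrt{N\cE},
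\]
with $K'=K'(K,T,h_1)$.

Now let $h\ge h_1$. Write $y=\alpha\hat y$ with $\hat y\in S_N$ and $\alpha>0$, and put $\zeta=x-\hat y$, $\zeta'=x'-\hat y$. We have $e(h)\le\E|\zeta|^2$ and $N-x\cdot x'=\frac12|\zeta-\zeta'|^2$. So the integrand in \eqref{e:sum} is at most $\E\,\zeta\cdot\zeta'$. Take $\psi=\zeta'\cdot x/\alpha$. Since $\Pi_x\hat y=-\zeta+|\zeta|^2x/(2N)$,
\[
L^y\psi=-\zeta\cdot\zeta'+\Big(\frac{|\zeta|^2}{2N}-\frac{N-1}{N\alpha}\Big)\zeta'\cdot x+\frac{\zeta'\cdot\nabla U(x)}\alpha,\qquad\zeta'\cdot x=\zeta'\cdot\zeta-\tfrac12|\zeta'|^2 .
\]
The point $\hat y$ is the closest point of $S_N$ to $y/h$, so $|\zeta|\le2|B_h|/h$. Thus $\zeta$ and $\zeta'$ have $L^4$ norm $O(\sqrt{N/h})$. The function $|y|^{-4}$ is superharmonic for $N\ge6$, so $\E\alpha^{-4}\le h^{-4}$. Lemma~\ref{l:ibp} and H\"older's inequality now give $\E\,\zeta\cdot\zeta'\le K_1Nh^{-3/2}$. Integrating the two bounds proves \eqref{e:central}.
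\end{proof}

\section{The dynamics of locally stationary measures}\label{s:dyn}

This section proves Theorem~\ref{t:dyn}. Replacing $\varphi_N$ by $(N\varphi_N+1)/(N+1)$, we may assume that $\varphi_N>0$. We work on the event $|y|\le K\sqrt N$, whose probability tends to one. The diffusion generated by $L^y$ and started at $x$ solves
\[
\mathrm dZ_s=b(Z_s)\dd s+\sqrt2\,\Pi_{Z_s}\mathrm dW_s,\qquad b(z)=\partial U(z)+y-\tilde\mu(z)z,
\]
where $\tilde\mu(z)=\mu(z)+(y\cdot z-1)/N$. Define
\[
c_N(z;\tau)=z\cdot M^y_\tau(z)/N,\qquad\dot c_N(z;\tau)=b(z)\cdot M_\tau^y(z)/N.
\]
Both are bounded and Lipschitz in $\tau$, uniformly in $N$. Passing to a subsequence and using Skorokhod's theorem, we may assume that $c_N(x;\cdot)$ and $\dot c_N(x;\cdot)$ converge locally uniformly, jointly with $\mu(x)$. Call the random limits $C$ and $\dot C$, and extend both to $\R$ as even functions. We will show that $C=C_{\mu+h}$. This is a function of $\mu$ alone, so the convergence in (b) will then hold along the original sequence.

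\begin{lemma}\label{l:corr}
For all $r,s\ge0$, in probability,
\begin{gather*}
Z_r\cdot Z_s/N\to C(r-s),\qquad b(Z_r)\cdot Z_s/N\to\dot C(r-s),\qquad M^y_r(x)\cdot M^y_s(x)/N\to C(r+s),\\
\tilde\mu(Z_s)\to\mu+h,\qquad y\cdot(Z_s-x)/N\to0.
\end{gather*}
On $[0,\infty)$, the function $C$ is non-negative, convex and non-increasing, with $C'=\dot C$ and $C'(0)=-1$.
\end{lemma}

\begin{proof}
Let $X$ solve the same equation as $Z$, with the same noise and the additional drift $\nabla\log\varphi_N$. Given $y$, the process $X$ is stationary and reversible for the conditional law $\nu_y\propto e^{y\cdot x}\nu_N$ of $x$. We extend it to negative times. The coefficients of the equation for $Z$ are Lipschitz, uniformly in $N$, and $\E|\nabla\log\varphi_N(X_s)|^2=o(N)$. Gronwall's lemma gives $\E|X_s-Z_s|^2=o(N)$ for each $s\ge0$.

By \eqref{e:BE}, $x\cdot Z_\tau/N-c_N(x;\tau)$ and $b(x)\cdot Z_\tau/N-\dot c_N(x;\tau)$ tend to zero. The pair $(X_r,X_s)$ has the law of $(X_0,X_{|r-s|})$. Hence, for all real $r,s$,
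\[
X_r\cdot X_s/N-c_N(X_r;|r-s|)\to0,\qquad b(X_r)\cdot X_s/N-\dot c_N(X_r;|r-s|)\to0 .
\]
Reversibility also gives
\[
\E\big[(f(X_r)-f(X_0))^2\,\big|\,y\big]\le2|r|\int|\nabla f|^2\dd\nu_y.
\]
The functions $c_N(\cdot;\tau)$, $\dot c_N(\cdot;\tau)$, $\tilde\mu$ and $z\mapsto y\cdot z/N$ have gradients of size $O(N^{-1/2})$. So they are asymptotically constant along $X$. As $y\cdot x/N\to h$, this proves all the limits except the third.

Given $(x,y)$, the forward and backward halves of $X$ are independent and have the same law. Each is close to a copy of $Z$, so \eqref{e:BE} gives $X_r\cdot X_{-s}=M_r^y(x)\cdot M_s^y(x)+o(N)$. This is the third limit. It implies $C\ge0$ and $C(r+s)^2\le C(2r)C(2s)$. Thus $C$ is convex, and being bounded it is non-increasing. Finally, the scalar product of the equation for $Z$ with $x$ gives $C(\tau)=1+\int_0^\tau\dot C$, and $b(x)\cdot x=1-N$.
\end{proof}

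The next lemma is the only place where the law of the disorder enters, apart from \eqref{e:bounds}. Write $U(z)=\langle J,\se(z)\rangle$ with $\se(z)=-\beta N^{-(p-1)/2}z^{\otimes p}$, so that $\langle\se(z),\se(z')\rangle=N\xi(z\cdot z'/N)$. A \emph{test} consists of a time $t$ and, for each $N$, a linear map $\Phi:\R^d\to\R^{N^p}$, with $d\le N$, which is a measurable function of the path $(Z_s)_{s\le t}$. For $v\in\R^d$ put $\phi_v(z)=\langle\Phi v,\se(z)\rangle$. Define $Y\in\R^d$ and $\sV\ge0$ by
\begin{gather*}
Y\cdot v=\langle J,\Phi v\rangle-\frac12\big[\phi_v(Z_t)-\phi_v(Z_0)\big]+\frac12\int_0^t(L^y\phi_v)(Z_r)\dd r,\\
\sV=\sup_{|v|=1}\Big(|\Phi v|^2+\frac12\int_0^t|\nabla\phi_v(Z_r)|^2\dd r\Big).
\end{gather*}
The path is held fixed when $\phi_v$ is differentiated.

\begin{lemma}\label{l:gauss}
Fix a countable family of tests. For almost every disorder, every locally stationary sequence and every $h\ge0$, there is a constant $K$ such that each test in the family satisfies $\E[\,|Y|^2/\sV\,]\le KN$ for all large $N$. Here $0/0=0$.
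\end{lemma}

\begin{proof}
Consider the reference experiment in which $J$, $y$ and $Z_0$ are independent and $Z_0\sim\omega$. We take $y=0$ if $h=0$, and $y$ standard Gaussian otherwise. By the formulas of Girsanov and It\^o, the conditional density of $J$ given $(y,Z)$ is proportional to $e^{-\mathcal S(J)}$, where
\[
\mathcal S(J)=\frac{|J|^2}2-\frac{U_y(Z_t)-U_y(Z_0)}2+\int_0^t\Big(\frac{\Delta U_y}2+\frac{|\nabla U_y|^2}4\Big)(Z_r)\dd r .
\]
This function is quadratic in $J$. Its gradient is therefore conditionally a centered Gaussian vector, whose covariance is the Hessian of $\mathcal S$. Now $Y\cdot v$ is the derivative of $\mathcal S$ in the direction $\Phi v$. So $Y$ is conditionally a centered Gaussian vector with covariance at most $\sV I$, and $\E\exp(|Y|^2/(4\sV))\le2^{N/2}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely the same expectation conditioned on $J$ is at most $e^N$ for large $N$.

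Fix such a disorder. The actual law of $(y,Z)$ differs from the reference law only through the law of $(y,Z_0)$. Their relative entropy is at most $\Ent(\nu_N|\omega)+K_hN$. The logarithmic Sobolev inequality on $S_N$ \cite{BGL14} and \eqref{e:bounds} give
\[
\Ent(\nu_N|\omega)\le K\int|\nabla U+\nabla\log\varphi_N|^2\dd\nu_N\le KN.
\]
The entropy inequality concludes the proof.
\end{proof}

The point is that $K$ does not depend on $t$. We will choose tests whose variance decays like $1/t$. We always let $N\to\infty$ first. By boundedness, Lemma~\ref{l:corr} may then be applied under the time integrals. If $k$ has total variation $V$, and $0\le\tau\le T<t$, then
\begin{equation}\label{e:shift}
\int_\R|k(s+\tau)-k(s)|\dd s\le\tau V,\qquad\Big|\int_0^{t-T}k(s)(Z_{s+\tau}-Z_s)\dd s\Big|\le\tau\sqrt N\big(V+2\sup|k|\big).
\end{equation}
The total variation of $C$ and the $L^1$ norm of $\dot C$ on $\R$ are at most $2$. For the functions used below, the second-order part of $L^y\phi_v=b\cdot\partial\phi_v+\Tr(\Pi\,\partial^2\phi_v)$ is smaller by a factor $1/N$, and we drop it.

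\subsection{The mode-coupling equation}
Fix rational $0<\tau<t$ and put $v_s=Z_{s+\tau}-Z_s$. Take $d=1$ and
\[
\Phi=\frac1t\int_0^{t-\tau}\partial_{v_s}\se(Z_s)\dd s,\qquad\text{so that}\qquad\phi(z)=\frac1t\int_0^{t-\tau}\xi'\Big(\frac{z\cdot Z_s}N\Big)z\cdot v_s\dd s .
\]
By \eqref{e:shift}, $|\phi(Z_r)|/N$ and $|\partial\phi(Z_r)|/\sqrt N$ are at most $K\tau/t+o(1)$. Since $|\Phi|^2=t^{-1}\int\partial\phi(Z_s)\cdot v_s\dd s$, it follows that $\sV/N\le K(\tau+\tau^2)/t+o(1)$. By Lemma~\ref{l:gauss}, $Y/N\to0$ in probability as $N\to\infty$ and then $t\to\infty$.

We now compute the same limit directly. Since $\partial U(z)=b(z)-y+\tilde\mu(z)z$,
\[
\frac{\langle J,\Phi\rangle}N=\frac1{Nt}\int_0^{t-\tau}v_s\cdot\partial U(Z_s)\dd s\longrightarrow C'(\tau)+1+(\mu+h)(C(\tau)-1).
\]
Define the integrable function
\[
\Lambda_\tau(u)=\xi''(C(u))\dot C(u)C(u-\tau)+\xi'(C(u))\dot C(u-\tau).
\]
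As $N\to\infty$, $N^{-1}\int_0^tL^y\phi(Z_r)\dd r$ tends to $t^{-1}\int_0^t\int_0^{t-\tau}(\Lambda_\tau-\Lambda_0)(r-s)\dd s\dd r$. As $t\to\infty$, this tends to $\int_\R(\Lambda_\tau-\Lambda_0)$.

Let $G(u)=\xi'(C(u))C(u-\tau)$ and $\bq=C(\infty)$. Then $\Lambda_\tau=-G'$ on $(-\infty,0)$ and $\Lambda_\tau=G'$ on $(\tau,\infty)$. On $(0,\tau)$ we have $\Lambda_\tau(u)=G'(u)+2\xi'(C(u))C'(\tau-u)$. Hence
\[
\frac12\int_\R\Lambda_\tau=\bq\xi'(\bq)-\xi'(1)C(\tau)+\int_0^\tau\xi'(C(\tau-s))C'(s)\dd s .
\]
The vanishing of the limit of $Y/N$ is exactly \eqref{e:mct} with $\varrho=\mu+h$. It extends from rational $\tau$ to all $\tau$ by continuity.

Put $\gamma(r)=\xi'(r)-\xi'(1)+\varrho=(1-r)^{-1}+\varrho-g(r)$. Letting $\tau\to\infty$ in \eqref{e:mct} gives $(1-\bq)\gamma(\bq)=1$, that is, $g(\bq)=\varrho$. If $\bq<C(\tau)<1$, then $C'(\tau)<0$ by convexity. Since $\gamma$ is increasing, \eqref{e:mct} yields
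\[
1>\int_0^\tau\gamma(C(\tau-s))|C'(s)|\dd s\ge\gamma(C(\tau))(1-C(\tau)).
\]
Thus $g>\varrho$ on $(\bq,1)$. This proves (a) and (b).

\subsection{The TAP equations}
Let $h=0$ and fix rational $1\le T<t$. Put
\[
\bar Z_s=\frac1T\int_s^{s+T}Z_r\dd r,\qquad m=\frac1t\int_0^tZ_r\dd r.
\]
Take $d=N$ and $\Phi v=t^{-1}\int_0^{t-T}(\partial_v\se(Z_s)-\partial_v\se(\bar Z_s))\dd s$. Then
\[
\phi_v(z)=(z\cdot v)\psi(z),\qquad\psi(z)=\frac1t\int_0^{t-T}\Big[\xi'\Big(\frac{z\cdot Z_s}N\Big)-\xi'\Big(\frac{z\cdot\bar Z_s}N\Big)\Big]\dd s .
\]
Let $z=Z_r$ or $z=\bar Z_r$. The limit $k(s)$ of $z\cdot Z_s/N$ has total variation at most $2$, and $z\cdot\bar Z_s/N$ tends to the mean of $k$ over $[s,s+T]$. So \eqref{e:shift} gives
\[
|\psi(z)|+\sqrt N|\partial\psi(z)|\le KT/t+o(1).
\]
Since $|\Phi v|^2=t^{-1}\int v\cdot(\partial\phi_v(Z_s)-\partial\phi_v(\bar Z_s))\dd s$, we get $\sV\le KT^2/t+o(1)$.

Write $\approx$ between two vectors if their distance, divided by $\sqrt N$, tends to zero in probability as $N\to\infty$ and then $t\to\infty$. Lemma~\ref{l:gauss} gives $Y\approx0$. The boundary terms in $Y$ are negligible, so
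\begin{equation}\label{e:Yvec}
\frac1t\int_0^{t-T}\big(\partial U(\bar Z_s)-\partial U(Z_s)\big)\dd s\approx\frac12\int_0^t\big[\psi(Z_r)\,b(Z_r)+(b\cdot\partial\psi)(Z_r)\,Z_r\big]\dd r .
\end{equation}
The equation for $Z$ gives $t^{-1}\int_0^tb(Z_r)\dd r\approx0$. Hence $t^{-1}\int_0^{t-T}\partial U(Z_s)\dd s\approx\mu m$.

Let $C_T(u)$ and $\dot C_T(u)$ be the means of $C$ and $\dot C$ over $[u-T,u]$. As $N\to\infty$, the quantities $t\psi(Z_r)$ and $t(b\cdot\partial\psi)(Z_r)$ tend to $\int_0^{t-T}\ell_i(r-s)\dd s$ for $i=1$ and $i=2$ respectively, where
\[
\ell_1=\xi'(C)-\xi'(C_T),\qquad\ell_2=\xi''(C)\dot C-\xi''(C_T)\dot C_T .
\]
Both functions are integrable. These two integrals may thus be replaced by the constants $\int_\R\ell_i$, with an error whose mean absolute value over $r\in[0,t]$ vanishes as $t\to\infty$. The first term on the right of \eqref{e:Yvec} is then negligible, and
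\begin{equation}\label{e:pretap}
\frac1t\int_0^{t-T}\partial U(\bar Z_s)\dd s\approx\Big(\mu+\frac12\int_\R\ell_2\Big)m .
\end{equation}

Finally let $T\to\infty$. Let $\varepsilon_T$ be the supremum of the means of $C-\bq\ge0$ over intervals of length at least $T$. Then $\varepsilon_T\to0$. Since $\dot C\le0$ has integral $-2(1-\bq)$ and $\mu=g(\bq)$,
\[
\mu+\frac12\int_\R\ell_2\longrightarrow g(\bq)+\xi'(\bq)-\xi'(1)+(1-\bq)\xi''(\bq)=a(\bq).
\]
The limits of $|m|^2/N$ and $x\cdot m/N$ lie in $[\bq,\bq+\varepsilon_T]$, and that of $|\bar Z_s-m|^2/N$ is at most $2\varepsilon_T$. By \eqref{e:bounds}, we may replace $\bar Z_s$ by $m$ in \eqref{e:pretap}, at a cost $K\sqrt{\varepsilon_TN}$. This proves (c), and with it Theorem~\ref{t:dyn}.\qed

\section{Logarithmic asymptotics: the upper bound}\label{s:upper}

Define
\[
s(q)=\tfrac12\log(1-q)-\tfrac12\xi_q(1).
\]
Theorem~\ref{t:central} bounds $\log D+\Ent(\nu|\omega)$ from above. We bound $\Ent(\nu|\omega)$ from below, by estimating the volume of $\mathcal B(q,\delta)$.

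We first recall the local structure of $U$ at a fixed point $\sigma\in S_N$; see \cite[Lemma 3.2]{ABC13} and \cite{Sub17b}. The variables $U(\sigma)$, $\nabla U(\sigma)$ and $G_\sigma=\nabla^2U(\sigma)+pU(\sigma)I/N$ are independent. The gradient has covariance $\xi'(1)I$, and $G_\sigma$ is a GOE matrix with off-diagonal variance $\xi''(1)/N$. On the slice $x\cdot\sigma=rN$,
\begin{equation}\label{e:slice}
U(x)=r^pU(\sigma)+r^{p-1}\nabla U(\sigma)\cdot x+U^\perp(x).
\end{equation}
Here $U^\perp$ is independent of $(U(\sigma),\nabla U(\sigma))$. It is a centered Gaussian field with covariance $N\xi_{r^2}(R)$, where $R$ is the overlap within the slice.

For Lipschitz $f$, the variable $\Tr f(G_\sigma)$ has Gaussian concentration with bounded variance. A net argument and \eqref{e:bounds} then show that, almost surely, the spectral measure of $G_\sigma$ converges to the semicircle law uniformly in $\sigma$. This law has radius $2\sqrt{\xi''(1)}=p\beta E_\infty$. For $w\in(0,1]$, its logarithmic potential at $p\beta E(w)$ is
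\[
\Omega(w)=\tfrac12\log(\xi''(1)/w)+\tfrac12w.
\]
Comparing with \eqref{e:theta},
\begin{equation}\label{e:KR}
\theta(w)=\tfrac12\log\big(e/\xi'(1)\big)+\Omega(w)-\tfrac12E(w)^2 .
\end{equation}

\begin{lemma}\label{l:vol}
Let $q\in[0,1)$ satisfy $w(q)\le1$, and let $\varepsilon>0$. There is a deterministic $\delta>0$ such that, almost surely,
\[
\limsup_{N\to\infty}\frac1N\log\omega(\mathcal B(q,\delta))\le s(q)+\theta_+(w(q))+\varepsilon .
\]
\end{lemma}

\begin{proof}
If $q=0$, then $U/N\ge\beta^2-\delta$ on $\mathcal B(0,\delta)$, and $s(0)=-\beta^2/2$. The claim follows from the Gaussian tail bound and Markov's inequality.

Let $q>0$, $w=w(q)$ and $E=E(w)$. We choose $\rho>0$ small, then $\eta>0$ much smaller, and put $\delta=\eta^2$. Let $x\in\mathcal B(q,\delta)$, let $m$ be as in the definition of this set, and let $\sigma=\sqrt Nm/|m|$. By homogeneity and \eqref{e:id}, $|\nabla U(\sigma)|\le K\delta\sqrt N$, and
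\begin{equation}\label{e:three}
\frac1N\big(U(\sigma),\ x\cdot\sigma,\ U(x)\big)\quad\text{is within $K\delta$ of}\quad\big(\beta E,\ \sqrt q,\ \beta Eq^{p/2}+\xi_q(1)\big).
\end{equation}
For small $v\perp\sigma$ put $\sigma_v=\sqrt{1-|v|^2/N}\,\sigma+v$. By \eqref{e:bounds},
\begin{equation}\label{e:taylor}
|\nabla U(\sigma_v)-\nabla^2U(\sigma)v|\le2|\nabla U(\sigma)|+K|v|^2/\sqrt N .
\end{equation}

Let $\mathsf B=(\nabla^2U(\sigma)^2+\rho^2I)^{1/2}$, and consider the ellipsoid $|\mathsf Bv|\le\eta\sqrt N$. On it, $|v|\le\eta\sqrt N/\rho$. So $(x,\sigma_v)$ belongs to the set $\mathcal P$ of pairs $(x,\sigma')$ which satisfy \eqref{e:three} with error $K\eta/\rho$, and for which
\[
|\nabla U(\sigma')|\le\eta'\sqrt N,\qquad\eta'=\eta(1+K\eta/\rho^2).
\]
Write $V(\eta)$ for the volume of a ball of radius $\eta\sqrt N$ in $\R^{N-1}$. The points $\sigma_v$ fill a surface area of at least $V(\eta)/\det\mathsf B$. By the uniform semicircle law, $\det\mathsf B\le e^{N(\Omega(w)+\varepsilon/3)}$ for large $N$, if $\rho$ and $\eta$ are small. Fubini's theorem gives
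\[
\omega(\mathcal B(q,\delta))\le e^{N(\Omega(w)+\varepsilon/3)}\,\frac{|S_N|}{V(\eta)}\,(\omega\otimes\omega)(\mathcal P).
\]

We bound the mean of $(\omega\otimes\omega)(\mathcal P)$ using \eqref{e:slice}. The condition on the gradient has probability at most $V(\eta')(2\pi\xi'(1))^{-(N-1)/2}$. The three conditions \eqref{e:three} contribute the exponents $-E^2/2$, $\frac12\log(1-q)$ and $-\xi_q(1)/2$, up to errors that vanish with $\eta$. Moreover $|S_N|=(2\pi e)^{N/2+o(N)}$ and $V(\eta')/V(\eta)\le e^{NK\eta/\rho^2}$. By \eqref{e:KR}, the exponents add up to $s(q)+\theta(w)$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

Let $\hat g(r)=\min_{r'\in[r,1)}g(r')$, and put
\[
\cA(q)=\frac12\int_q^1\big(g(r)-\hat g(r)\big)\dd r .
\]

\begin{proposition}\label{p:upper}
For almost every disorder the following holds. Along a subsequence, let $f_1,\dots,f_D$, with $D=D_N\ge1$, be smooth and orthonormal with $\cE=o(N)$. Let $x\sim\nu=D^{-1}\sum_jf_j^2\,\pi$, and suppose that $\mu(x)$ converges in law to $\mu$. Then $\bq=Q(\mu)$ lies in $\cQ$, and
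\[
\limsup_{N\to\infty}\frac1N\log D\le\E\big[\theta_+(w(\bq))+\cA(\bq)\big].
\]
\end{proposition}

\begin{proof}
The measures $\nu$ are locally stationary, so Theorem~\ref{t:dyn} applies. In \eqref{e:central} let $N\to\infty$, then $T\to\infty$, then $h_1\to\infty$. By parts (a) and (b) of that theorem,
\[
\limsup_{N\to\infty}\frac{\log D+\Ent(\nu|\omega)}N\le\frac12\E\int_0^\infty\Big(\frac1{1+h}-\big(1-Q(\mu+h)\big)\Big)\dd h .
\]
The integrand is $O(h^{-2})$, uniformly in $\mu$. To evaluate the integral, let $h_1$ be large and put $r_1=Q(\mu+h_1)$. Since $g(\bq)=\hat g(\bq)=\mu$,
\begin{align*}
\int_0^{h_1}(1-Q(\mu+h))\dd h&=\int_{\bq}^1\min\{\hat g(r)-\mu,h_1\}\dd r=\int_\bq^{r_1}(1-r)g'(r)\dd r-2\cA(\bq)\\
&=\log h_1+2s(\bq)-2\cA(\bq)+o(1).
\end{align*}
In the last step we used $h_1(1-r_1)\to1$ and $\int_q^1(1-r)\xi''(r)\dd r=\xi_q(1)$. Therefore
\begin{equation}\label{e:up1}
\limsup_{N\to\infty}\frac{\log D+\Ent(\nu|\omega)}N\le\E\big[\cA(\bq)-s(\bq)\big].
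\end{equation}

The variable $\bq$ lies in a deterministic compact subset of $\{q\in[0,1):w(q)\le1\}$. On this set $\Psi(q)=s(q)+\theta_+(w(q))$ is continuous. Fix a rational $\varepsilon>0$. By Lemma~\ref{l:vol} and compactness, we can choose deterministic pairs $(q_j,\delta_j)$, $j\le n$, with two properties. First, the sets $\mathcal B_j=\mathcal B(q_j,\delta_j)$ satisfy $\omega(\mathcal B_j)\le\omega_j:=e^{N(\Psi(q_j)+\varepsilon)}$ for large $N$. Second, every $q$ in the compact set has an index $j(q)$ such that $\mathcal B(q,\delta_{j(q)}/2)\subset\mathcal B_{j(q)}$ and $|\Psi(q)-\Psi(q_{j(q)})|\le\varepsilon$.

By Theorem~\ref{t:dyn}(c), $x\in\mathcal B_{j(\bq)}$ with probability tending to one. Apply the entropy inequality to the function $\log(1+\sum_j\boldsymbol1_{\mathcal B_j}/\omega_j)$. This gives
\[
\Ent(\nu|\omega)\ge-N\big(\E\Psi(\bq)+2\varepsilon+o(1)\big)-\log(n+1).
\]
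Subtract this from \eqref{e:up1} and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{t:main} and~\ref{t:energy}]
Along any subsequence, we may pass to a further one on which $\mu(x)$ converges in law. Lemma~\ref{l:ineq} shows that $\theta_+(w(q))+\cA(q)\le\Sigma(\beta)$ for all $q\in\cQ$. Proposition~\ref{p:upper}, applied to the eigenfunctions, then gives the upper bound in Theorem~\ref{t:main}, almost surely.

In Theorem~\ref{t:energy} the functions are supported where $\mu(x)>g(q)$. Hence $\bq\ge q\ge q_*$. On $[q_*,1)$ the function $\cA$ vanishes and $w$ decreases, so the bound is $\theta_+(w(q))$.
\end{proof}

\section{The TAP states and the lower bound}\label{s:lower}

Fix $q\in(q_*,1)$ with $\theta(w(q))>0$. Put $w=w(q)<1$ and $E=E(w)>E_\infty$. For $\sigma\in S_N$ let
\[
\cW_\sigma(\delta)=\big\{x\in S_N:|x\cdot\sigma/N-\sqrt q|\le\delta,\ |\mu(x)-g(q)|\le\delta\big\}.
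\]
We use two known results.
\begin{itemize}
\item[(i)] For $E>E_\infty$ with $\Theta_{0,p}(-E)>0$, the number of critical points with $H_{N,p}<-NE$, divided by its mean, tends to one in probability \cite[Corollary 2]{Sub17a}. For every $E>E_\infty$ the mean is $e^{N\Theta_{0,p}(-E)+o(N)}$ \cite[Theorem 2.8]{ABC13}.
\item[(ii)] Consider a mixed spherical model without external field, with covariance $N\tilde\xi(R)$. If $\tilde\xi(r)+r+\log(1-r)\le0$ on $[0,1)$, then its limiting free energy is $\tilde\xi(1)/2$ \cite{Tal06,Che13}.
\end{itemize}

\begin{lemma}\label{l:wells}
There is $\rho>0$ such that for every small $\delta>0$ there is $c>0$ with the following property. With probability tending to one, there is a set $\mathcal C\subset S_N$ of at least $e^{N\theta(w)-o(N)}$ points, at mutual distances at least $\rho\sqrt N$. Each $\sigma\in\mathcal C$ carries a smooth function $f_\sigma$, supported in $\cW_\sigma(2\delta)$, with
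\[
\int f_\sigma^2\dd\pi=1,\qquad\int|\nabla f_\sigma|^2\dd\pi\le e^{-cN}.
\]
\end{lemma}

\begin{proof}
Fix $\sigma$. Condition on $\nabla U(\sigma)=0$ and $U(\sigma)=\beta NE'$, where $E'\in(E,E+\eta]$ and $\eta$ is small. By \eqref{e:slice}, the points with $x\cdot\sigma=rN$ and $U^\perp(x)=\zeta N$ contribute to $\E\int e^U\dd\omega$ with the exponent
\begin{equation}\label{e:band}
\cF(r^2)-\frac{(\zeta-\xi_{r^2}(1))^2}{2\xi_{r^2}(1)}+O(\eta),\qquad\cF(v)=\beta Ev^{p/2}+\tfrac12\log(1-v)+\tfrac12\xi_v(1).
\end{equation}
By \eqref{e:id}, $\cF'(v)=\frac12p\beta v^{p/2-1}\big(E-E(w(v))\big)$. The function $E(w(v))$ is strictly increasing near $q$, so $\cF$ has a strict local maximum at $q$. At $r=\sqrt q$ and $\zeta=\xi_q(1)$, \eqref{e:id} gives $\mu(x)=g(q)+O(\eta)$.

Consequently, for small $\delta$ there is $c>0$ such that, for small $\eta$, the integral of $e^U$ over
\[
\mathcal O_\sigma=\{x:|x\cdot\sigma/N-\sqrt q|\le2\delta\}\setminus\cW_\sigma(\delta)
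\]
has mean at most $e^{N(\cF(q)-5c)}$.

Next write $\xi_q(r)=\sum_{k=2}^pc_kr^k$. We have $2c_2=w<1$. Since $q\ge q_c$,
\[
\frac{(k+1)c_{k+1}}{kc_k}=\frac{p-k}k\cdot\frac{1-q}q\le1\qquad(2\le k<p).
\]
Hence $c_k\le1/k$ for all $k$, and (ii) applies to $U^\perp$ on the slice $r=\sqrt q$.

Call $\sigma$ \emph{good} if the following three conditions hold:
\begin{itemize}
\item $\int_{\mathcal O_\sigma}e^U\dd\omega\le e^{N(\cF(q)-4c)}$;
\item the mean of $e^{U^\perp}$ over the slice $r=\sqrt q$ is at least $e^{N(\xi_q(1)/2-c)}$;
\item $\nabla^2U(\sigma)\le-\frac12p\beta(E-E_\infty)I$.
\end{itemize}
By Markov's inequality and Gaussian concentration, the conditional probability that $\sigma$ is not good is at most $e^{-c'N}$, uniformly in $E'$.

We count the critical points in this energy window that are not good by the Kac--Rice formula \cite[Chapter 6]{AW09}, and separate the determinant by the Cauchy--Schwarz inequality. If $E'=E(w')$, the concentration of $\Tr\log(\nabla^2U(\sigma)^2+\varepsilon I)$ shows that the conditional $L^2$ norm of the determinant is at most $e^{N\Omega(w')+o(N)}$. By \eqref{e:KR} and the monotonicity of $\theta$, the mean number of such points is at most $e^{N(\theta(w)-c'/2)+o(N)}$. By (i), the set $\mathcal C$ of good critical points in the window therefore has the required size. Its points are separated by \eqref{e:taylor} and the third condition, with $\rho$ independent of $\delta$.

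Let $\sigma\in\mathcal C$. By \eqref{e:bounds}, the second condition extends from the slice to a band of width $1/N$ in $r$. Together with the first condition, this gives $\int_{\cW_\sigma(\delta)}e^U\dd\omega\ge e^{N(\cF(q)-2c)}$. Choose a smooth $\chi:\R\to[0,1]$, equal to one on $[-\delta,\delta]$ and supported in $(-2\delta,2\delta)$. The function
\[
\chi(x\cdot\sigma/N-\sqrt q)\,\chi(\mu(x)-g(q))
\]
equals one on $\cW_\sigma(\delta)$. Its gradient is $O(N^{-1/2})$ and vanishes outside $\mathcal O_\sigma$. Normalizing it gives $f_\sigma$.
\end{proof}

The supports of the $f_\sigma$ may overlap. We now show that the dynamics recovers $\sigma$ from a sample of $f_\sigma^2\pi$. This forces the functions to span a large space.

\begin{proof}[Proof of the lower bounds in Theorems~\ref{t:main} and~\ref{t:energy}]
Let $q_*\le q_0<q$, and take $\delta$ so small that $\cW_\sigma(2\delta)\subset\{H_{N,p}<Nu(q_0)\}$. It suffices to work along subsequences on which the event of Lemma~\ref{l:wells} eventually holds almost surely. Fix the disorder.

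Choose $\sigma$ uniformly in $\mathcal C$, and then $x\sim f_\sigma^2\pi$. The law of $x$ is locally stationary, and we may assume that $\mu(x)$ converges to some $\mu$. Since $|\mu-g(q)|\le2\delta$ and $g'(q)>0$, we have $Q(\mu)\le q+K\delta$. By Theorem~\ref{t:dyn}, there is $T$ such that $\E|M_T(x)|^2\le N(q+2K\delta)$ for large $N$.

Let $\psi=\sigma\cdot\int_0^TM_s\dd s$. Integration by parts and \eqref{e:BE} give
\[
\Big|\int\sigma\cdot(M_T(x)-x)f_\sigma^2\dd\pi\Big|=\Big|\int(L\psi)f_\sigma^2\dd\pi\Big|\le K_T\sqrt N\,e^{-cN/2}.
\]
Hence $\E\,\sigma\cdot M_T(x)\ge N(\sqrt q-3\delta)$ for large $N$, and so
\[
\E|M_T(x)-\sqrt q\,\sigma|^2\le K'\delta N,
\]
where $K'$ does not depend on $\delta$. The sets
\[
D_\sigma=\big\{x:|M_T(x)-\sqrt q\,\sigma|<\tfrac12\rho\sqrt{qN}\big\},\qquad\sigma\in\mathcal C,
\]
are disjoint. Put $v_\sigma=\boldsymbol1_{D_\sigma}f_\sigma$. If $K'\delta\le q\rho^2/8$, Markov's inequality shows that the average of $\|v_\sigma\|^2$ over $\mathcal C$ is at least $1/2$. Here the norms are those of $L^2(\pi)$.

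Let $\mathsf P$ be the spectral projection of the Dirichlet problem in $\{H_{N,p}<Nu(q_0)\}$ onto $[0,\lambda_N)$. Then $\|f_\sigma-\mathsf Pf_\sigma\|^2\le e^{-cN}/\lambda_N\to0$. Therefore, uniformly in $\sigma$,
\[
\|\mathsf Pv_\sigma\|\ge\langle v_\sigma,\mathsf Pf_\sigma\rangle\ge\|v_\sigma\|^2-o(1).
\]
The $v_\sigma$ are orthogonal and have norm at most one. By Jensen's inequality,
\[
\cN_N(\lambda_N;u(q_0))=\Tr\mathsf P\ge\sum_{\sigma\in\mathcal C}\|\mathsf Pv_\sigma\|^2\ge\big(\tfrac14-o(1)\big)|\mathcal C|.
\]
Letting $q\downarrow q_0$ proves the lower bound in Theorem~\ref{t:energy} when $\theta(w(q_0))>0$. Otherwise that bound is trivial. Theorem~\ref{t:main} follows, because $\cN_N(\lambda)\ge\max\{1,\cN_N(\lambda;u(q_*))\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:trace}]
The operator $-L$ is unitarily equivalent to $-\Delta+\frac14|\nabla U|^2+\frac12\Delta U$, which is at least $-\Delta-KN$. The spherical harmonics of degree $k$ have eigenvalue at least $k/2$ and multiplicity at most $\binom{N+k-1}k$. Hence $\Tr e^L\le e^{KN}$. For $t=t_N$ we obtain
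\[
e^{-1}\cN_N(1/t)\le\Tr e^{tL}\le\cN_N(N/\sqrt t)+e^{-(t-1)N/\sqrt t}\,e^{KN}.
\]
Both cutoffs are admissible, and the last term tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:typical}]
Pass to a subsequence along which $N^{-1}\log D\to\Sigma(\beta)$ almost surely. Fix the disorder, and let $\mu$ be any limit in law of $\mu(x)$. Proposition~\ref{p:upper} and the case of equality in Lemma~\ref{l:ineq} force $Q(\mu)=q_*$ almost surely. By Theorem~\ref{t:dyn}(a), $\mu=g(q_*)$. This is the claim about the energy. The other claims follow from parts (a) and (b) of the same theorem.
\end{proof}

\appendix
\section{An inequality for the complexity}\label{a:ineq}

On $\cQ$, the term $\cA$ is non-zero only when $\bth<\beta<\beta_d$. It appears because the field $y_h$ can then drive a state through a dynamical transition, which creates slow modes that the original dynamics does not have. The next lemma shows that this loss never affects the count.

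\begin{lemma}\label{l:ineq}
For every $q\in\cQ$ we have $\theta_+(w(q))+\cA(q)\le\Sigma(\beta)$. If $\Sigma(\beta)>0$, equality holds only for $q=q_*$.
\end{lemma}

\begin{proof}
Suppose that $\beta\le\bth$ or $q\ge q_*$. Then $g$ increases on $[q,1)$, so $\cA(q)=0$. Also $w(q)<w(q_*)$ unless $q=q_*$. The claim follows in this case.

Now let $\beta>\bth$ and $q<q_*$, so that $\Sigma(\beta)=\theta(1)$. Let $q_-<q_c$ solve $w(q_-)=1$. The function $g$ increases on $[0,q_-]$, decreases on $[q_-,q_*]$, and increases on $[q_*,1)$. Since $q\in\cQ$, we have $g(q)<g(q_*)$. So there is $q_0\in(q,q_-)$ with $g(q_0)=g(q_*)$, and
\[
2\cA(q)=2\cA(0)=\int_{q_0}^{q_*}(g(r)-g(q_*))\dd r.
\]
As $w(q)\le w(q_0)$, it suffices to prove that
\begin{equation}\label{e:two}
\cA(0)<\theta(1)\qquad\text{and}\qquad\cA(0)<\theta(1)-\theta(w(q_0)).
\end{equation}

We have $g(r)-g(0)=r/(1-r)-\xi'(r)>0$ on $(0,1)$, which means that $\beta<\beta_d$. The function
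\[
g(r)-\hat g(r)=\max_{r'\ge r}\Big[\frac1{1-r}-\frac1{1-r'}+p\beta^2\big(r'^{\,p-1}-r^{p-1}\big)\Big]
\]
increases with $\beta$, strictly where it is positive. At $\beta=\beta_d$ we have $q_0=0$, $q_*=(p-2)/(p-1)$ and $\xi'(q_*)=p-2$. At that temperature,
\[
2\cA(0)=-\log(1-q_*)-q_*-\xi(q_*)=2\theta(1).
\]
This proves the first inequality in \eqref{e:two}.

For the second, integrate by parts and discard the interval $(q_-,q_*)$, on which $g'<0$:
\[
2\cA(0)=\int_{q_0}^{q_*}(q_*-r)g'(r)\dd r<\int_{q_0}^{q_-}(q_*-r)\frac{1-w(r)}{(1-r)^2}\dd r .
\]
On the other hand,
\[
\theta'(w)=\frac{(1-w)(p-1-w)}{2pw^2}\ge\frac{(p-2)(1-w)}{2pw},\qquad\frac{w'(r)}{w(r)}=\frac{p(q_c-r)}{r(1-r)}.
\]
Therefore
\[
2\theta(1)-2\theta(w(q_0))\ge\int_{q_0}^{q_-}d(r)\frac{1-w(r)}{(1-r)^2}\dd r,\qquad d(r)=\frac{(p-2)(1-r)(q_c-r)}r .
\]
It remains to show that $q_*\le r+d(r)$ for $0<r\le q_-$.

Write $d=d(r)$. We may assume that $v=d/(1-r)<1$. Put $\rho=p(q_c-r)/r=pv/(p-2)$, so that $0<\rho<3$, and put
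\[
z=\frac dr=\frac{v(2+\rho)}{p-2}=\frac{\rho(2+\rho)}p.
\]
We use $\log(1+z)\le z-z^2/(2(1+z))$ and $2\log(1-v)\le-2v-v^2$. They give
\[
\log\frac{w(r+d)}{w(r)}=(p-2)\log(1+z)+2\log(1-v)\le\frac{2v^2}{p-2}\Big(1-\frac{(2+\rho)^2}{4(1+z)}\Big).
\]
The right side is at most zero, because $z\le\rho(2+\rho)/3\le\rho+\rho^2/4$ for $\rho\le4$. So $w(r+d)\le w(r)\le1$. Finally, $d=(2+\rho)(q_c-r)$ gives $r+d>q_c$. Hence $r+d\ge q_*$.
\end{proof}

\end{document}
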